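\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lg}{\mathcal L}
\newcommand{\Vg}{\mathcal V}
\newcommand{\Mg}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf Construction of chaotic and discretely self-similar blow-up solutions for the cubic Complex Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

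\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the one-dimensional cubic Complex Ginzburg-Landau equation which blow up at a single point, at the Type I rate, and approach no self-similar profile, even along a sequence of times. In similarity variables they consist of two pulses, whose relative phase follows an arbitrarily prescribed sequence of signs. The limit set of a single solution can have positive topological entropy, and every periodic sequence gives a discretely self-similar solution. This holds for an open set of parameters. Hence the asymptotic self-similarity theorem of Giga and Kohn does not extend to this equation. The proof reduces the problem to a slowly perturbed pendulum and concludes by a topological argument. It uses no numerical computation.
\end{abstract}

\section{Introduction}

The subject of this paper is the Complex Ginzburg-Landau (CGL) equation
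\begin{equation}\label{GL}
u_t=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N,\C),
\end{equation}
where $\beta,\delta\in\R$ and $p>1$. A linear term, of lower order at a singularity, is often added; we leave it out. The case $N=1$, $p=3$ was derived by Stewartson and Stuart \cite{SS71} for plane Poiseuille flow, and its singular solutions model the bursts seen near subcritical oscillatory instabilities \cite{HS72,PSKK98,AK02}. The cubic equation has the scaling of the Navier-Stokes equations, and a dissipative version of it serves as a model for their singularities \cite{PS01,DF24,DS26}.

Suppose that $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T<\infty$. A point $x_*$ is a blow-up point if $u$ is unbounded in every neighborhood of $(x_*,T)$. Blow-up is of Type I if $(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}$ stays bounded. In the similarity variables
\begin{equation}\label{sim}
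w(y,s)=(T-t)^{\frac{1+i\delta}{p-1}}u(x,t),\qquad y=\frac{x-x_*}{\sqrt{T-t}},\qquad s=-\log(T-t),
\end{equation}
the equation becomes
\begin{equation}\label{eqw}
w_s=(1+i\beta)\Delta w-\tfrac12 y\cdot\nabla w-\tfrac{1+i\delta}{p-1}w+(1+i\delta)|w|^{p-1}w.
\end{equation}

\begin{definition}
A bounded solution $w$ of \eqref{eqw} is \emph{self-similar} if $w=e^{i\omega s}w_0(y)$ for some $\omega\in\R$; then $w_0$ is a \emph{self-similar profile}. It is \emph{discretely self-similar} if $w(y,s+S)=e^{i\Theta}w(y,s)$ for some $S>0$ and $\Theta\in\R$. For a Type I solution, the \emph{limit set} $\Omega$ at $x_*$ is the set of locally uniform limits of $w(\cdot,s_n)$ with $s_n\to\infty$. It is compact, and invariant under \eqref{eqw}.
\end{definition}

For the real heat equation ($\beta=\delta=0$), Giga and Kohn \cite{GK85} found a Lyapunov functional for \eqref{eqw}. It shows that $\Omega$ consists of stationary solutions. The classification of blow-up by Herrero and Vel\'azquez \cite{HV93,V93} starts from this fact.

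For CGL no such functional is known, and the theory has advanced through examples. The parameters are called subcritical, critical or supercritical when $p-\delta^2-\beta\delta(p+1)$ is positive, zero or negative. Stable blow-up was constructed in the subcritical case by Zaag \cite{Z98} and Masmoudi and Zaag \cite{MZ08}; see Chen, Hou, Nguyen and Wang \cite{CHNW24} for higher dimensions. The critical case was treated by Nouaili and Zaag \cite{NZ18} for $\beta=0$, and by Duong, Nouaili and Zaag \cite{DNZ19} for $\beta\ne0$. The same three authors obtained flat blow-up for $\beta=0$ and every $\delta$ \cite{DNZ23}. In all these works $w$ tends locally to a constant, up to a phase. For the dissipative version, nonconstant self-similar solutions were computed in \cite{PS01,BRW05} and proved to exist, with computer assistance, by Dahne and Figueras \cite{DF24}.

All these singularities are asymptotically self-similar. As noted in \cite{DNZ23}, there is no classification for CGL, and the first question is whether the theorem of Giga and Kohn remains true. Periodic or chaotic motion in similarity variables has long been considered as a possible alternative for equations without gradient structure; see the survey \cite{EF09}. To our knowledge, neither had been shown to occur for CGL.

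\subsection{Statement of the results}

We show that both occur for the original equation, with $N=1$ and $p=3$. For $0<a<1$, put
\[
\beta_a=\frac{1-a^2}{2a},\qquad \delta_a=\frac{2+a^2}{a},\qquad S_a(y)=(\sech y)^{1+ia}.
\]

\begin{theorem}[Chaotic blow-up]\label{thm1}
Let $N=1$ and $p=3$. There are $a_0>0$ and an open set $\mathcal P$ of supercritical parameters, whose closure contains the arc $\{(\beta_a,\delta_a):0<a<a_0\}$, with the following property.

Let $(\beta,\delta)\in\mathcal P$ and define $a$ by $\beta=\beta_a$. There are positive constants $B,\lambda_0,y_0,c_0,C_0$, with $|S_a(2\lambda_0y_0)|\le\frac1{100}$, such that for every sequence $(\sigma_k)_{k\ge0}$ in $\{-1,1\}$, equation \eqref{GL} has a solution with Schwartz initial data which blows up in finite time $T$, at exactly one point $x_*$. Moreover:

(i) We have $c_0\le\sqrt{T-t}\,\|u(t)\|_{L^\infty}\le C_0$, and there are continuous real functions $\theta$ and $\ph$ such that for all $y\in\R$ and $s\ge-\log T$,
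\begin{equation}\label{shape}
\Big|w(y,s)-Be^{i\theta(s)}\Big[S_a\big(\lambda_0(y+y_0)\big)+e^{i\ph(s)}S_a\big(\lambda_0(y-y_0)\big)\Big]\Big|\le\frac B{100}.
\end{equation}

(ii) There are integers $j_k$ and times $-\log T=s_0<s_0'<s_1<s_1'<\cdots$, with $c_0\le s_{k+1}-s_k\le C_0$, such that:
\begin{itemize}
\item on $[s_k,s_k']$ (the $k$-th burst), $\ph$ swings back and forth between the $\frac1{100}$-neighborhoods of $2\pi j_k$ and $2\pi(j_k+\sigma_k)$, starting from the former;
\item on $[s_k',s_{k+1}]$ (the $k$-th pause), $|\ph-2\pi j_{k+1}|\le\frac1{100}$.
\end{itemize}

(iii) The limit set $\Omega$ contains no self-similar profile.

(iv) If $(\sigma_k)$ contains every finite word, the flow of \eqref{eqw} on $\Omega$ has positive topological entropy.
\end{theorem}

\begin{theorem}[Discretely self-similar blow-up]\label{thm2}
Let $(\beta,\delta)\in\mathcal P$. For every periodic sequence $(\sigma_k)$, equation \eqref{eqw} has a discretely self-similar solution on $\R\times\R$ which is not self-similar, satisfies $|w|\le C/(1+|y|)$, and obeys \eqref{shape} and (ii). Sequences which are not shifts of one another give different solutions, even up to a phase and a translation in $s$.
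\end{theorem}

\begin{rem}
By (iii), Type I blow-up for CGL cannot be classified by limiting profiles. It also follows that \eqref{eqw} has no continuous Lyapunov functional which decreases strictly along all bounded solutions that are not self-similar.
\end{rem}

\begin{rem}
The set $\mathcal P$ is a union of thin regions in which $\beta$ and $\delta$ are large. The solutions of Theorem \ref{thm1} are selected from explicit one-parameter families of data, each datum being a sum of two pulses. We do not claim that they are stable.
\end{rem}

We follow the plan of \cite{MZ08,DNZ19}: trap the solution, reduce to finitely many dimensions, and conclude by topology. Here, however, the trap surrounds a whole family of states on which the motion is recurrent. The building block is the explicit pulse of Hocking and Stewartson \cite{HS72} and Pereira and Stenflo \cite{PS77}. There are three points to settle.
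\begin{itemize}
\item The linearized operator at a pulse has continuous spectrum touching the imaginary axis. We show that it has neither unstable eigenvalues nor threshold resonances. This uses Kaup's explicit solutions \cite{K90} and an edge computation of the kind made by Kapitula and Sandstede \cite{KS98}.
\item There is no spectral gap and no maximum principle. We control the remainder in a weighted norm by compactness and Liouville theorems, as in the parabolic gluing method \cite{CDM20}. The collapse itself provides the damping far from the pulses.
\item The reduced equations are known only up to bounded errors. We find in them a mechanism for chaos which tolerates such errors. It is related to the multi-bump orbits of Kaper and Kova\v ci\v c \cite{KK96}, and we exploit it by stretching paths, as in \cite{KY01,PZ04}.
\end{itemize}
The interaction of distant solitons goes back to Karpman and Solov'ev \cite{KS81} and, for dissipative perturbations, to Malomed \cite{M91}. Zhu and Yang \cite{ZY07} observed chaotic scattering in such interactions. Turaev and Zelik \cite{TZ10} used soliton pairs to prove chaos for bounded solutions of Ginzburg-Landau type equations. In our setting the equation is scale invariant, so the size of each pulse is a dynamical variable, and the interaction drives the collapse.

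Section \ref{formal} explains the mechanism. Section \ref{formul} fixes the parameters and the decomposition. Section \ref{exist} constructs trapped solutions with a given itinerary, and Section \ref{final} proves the two theorems. The spectral analysis is in the Appendix.

\section{Formal approach}\label{formal}

From now on $N=1$, $p=3$, $\beta=\beta_a$ and $\delta>0$. Replacing $u(x,t)$ by $\sqrt{\delta/\beta}\,u(x,t/\beta)$ turns \eqref{GL} into
\begin{equation}\label{eq}
u_t=(i+\nu)u_{xx}+(i+\gamma)f(u),\qquad f(u)=|u|^2u,\quad \nu=\frac{2a}{1-a^2},\quad\gamma=\frac1\delta .
\end{equation}
Put
\[
\kappa=1+ia,\quad \gamma_a=\frac a{2+a^2},\quad\omega=\frac{(1+a^2)^2}{1-a^2},\quad A=\sqrt{\frac{(1+a^2)(2+a^2)}{1-a^2}},\quad Q=A\sech^\kappa .
\]
Since $Q''=\kappa^2Q-\kappa(\kappa+1)Q\sech^2$ and $i+\nu=i\bar\kappa^2/(1-a^2)$, we have
\begin{equation}\label{pulse}
(i+\nu)Q''+(i+\gamma_a)f(Q)=i\omega Q .
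\end{equation}
So for $\gamma=\gamma_a$, the pulse $\eta e^{i\omega\eta^2t}Q(\eta x)$ solves \eqref{eq} for every $\eta>0$. The rest of this section is heuristic and is not used in the proofs.

Take two distant pulses with sizes $\eta e^{\mp n/2}$, relative phase $\ph$ and distance $\zeta/\eta$. Each one feels the tail of the other through a complex coefficient $W=W_R+iW_I$, proportional to $e^{-\kappa\zeta}$. Let $h$ measure $\gamma-\gamma_a$. In the time $\int\eta^2dt$, the main terms are
\[
\dot\ph=2\omega n,\qquad \dot n=2W_I\sin\ph-\zeta nW_R'\cos\ph,\qquad\dot\zeta=\zeta(h+W_R\cos\ph).
\]
This is a pendulum with a slowly moving parameter $\zeta$. If $W_I>0$, then $\ph=0$ is its saddle.

We can choose $\zeta_0$ so that the energy gained in one swing along the separatrix changes sign at $\zeta_0$. We can then choose $h$ so that $\zeta$ increases very slowly while the pendulum rests at the saddle, and decreases at each swing. If the pendulum is released at $\zeta_0+\xi$ with $\xi>0$, it first loses energy and then regains it. It returns to the separatrix near $\zeta_0-\xi$. The number of swings depends on $\xi$, so some values of $\xi$ bring it to rest at the saddle again. It can wait there until $\zeta>\zeta_0$, and then fall to either side.

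\medskip\noindent\textbf{Summary.} This loop can be repeated forever, with a free sign at each turn. Most of the time is spent at the saddle, where the pulses attract each other. Since $\zeta$ is almost constant, $\eta$ must then grow, and this causes the blow-up.

\section{Formulation of the problem}\label{formul}

\subsection{Spectral properties of the pulse}

We write $\langle v,\psi\rangle=\re\int v\bar\psi$, $f'(Q)v=2|Q|^2v+Q^2\bar v$, $\Lambda Q=Q+zQ'$ and $Q_0=\sqrt2\sech$. The linearization of \eqref{pulse} is the $\R$-linear operator
\[
\Lg v=(i+\nu)v''-i\omega v+(i+\gamma_a)f'(Q)v .
\]
The symmetries give $\Lg(iQ)=\Lg Q'=0$ and $\Lg\Lambda Q=2i\omega Q$. The next result is proved in the Appendix.

\begin{prop}\label{spec}
For all small $a>0$ the following holds.

(i) The generalized kernel of $\Lg$ is spanned by $iQ,\Lambda Q,Q'$. The dual basis $\psi_\theta,\psi_\eta,\psi_x$ of the generalized kernel of $\Lg^*$ is continuous in $a$. The functions $\psi_\theta,\psi_\eta$ are even and $\psi_x$ is odd. They and their derivatives are $O((1+|z|)e^{-|z|})$, locally uniformly in $a$. As $a\to0$,
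\[
\psi_\eta\to\tfrac12Q_0\quad\text{and}\quad\tfrac83a\,\psi_x\to iQ_0'\quad\text{in }L^2 .
\]

(ii) Let $v_t=\Lg v$ on $\R\times(-\infty,0]$, with $|v|\le C(1+|z|)^{1/2}$ and $v(t)$ orthogonal to $\psi_\theta,\psi_\eta,\psi_x$ for all $t$. Then $v=0$.
\end{prop}

\subsection{Choice of the parameters}

For $|n|<\frac12$ and $\psi=\psi_\theta,\psi_\eta,-\psi_x$, define complex numbers $C_\theta(n),C_\eta(n),C_x(n)$ respectively by
\begin{equation}\label{defC}
\re\big(C_\bullet(n)Z\big)=\big\langle(i+\gamma_a)f'(Q)\big[ZA2^\kappa e^n\exp(\kappa e^nz)\big],\psi\big\rangle\qquad\text{for all }Z\in\C .
\end{equation}
They are smooth in $n$. From $\int Q_0^3e^z=4\sqrt2$, $\int Q_0^4=\frac{16}3$ and Proposition \ref{spec}, we get
\begin{equation}\label{limC}
C_\eta(0)\to8i,\qquad aC_x(0)\to6,\qquad\langle f(Q),\psi_\eta\rangle\to\tfrac83\qquad\text{as }a\to0 .
\end{equation}
Put $h=(\gamma-\gamma_a)\langle f(Q),\psi_\eta\rangle$, $c_1=2-2C_\eta'(0)/C_\eta(0)$, and
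\[
W(\zeta)=W_R+iW_I=C_\eta(0)e^{-\kappa\zeta},\qquad W_\theta=C_\theta(0)e^{-\kappa\zeta},\qquad W_x=C_x(0)e^{-\kappa\zeta}.
\]
Given $\zeta_0$ with $W_I(\zeta_0)>0$, define $\ep>0$ by $\ep^2=4\omega W_I(\zeta_0)$. We introduce the following functions of $\zeta$:
\begin{gather*}
g=W_I/W_I(\zeta_0),\qquad\ep^2\alpha_1=2\im W_\theta,\qquad\ep^2\alpha_2=2h,\qquad\ep^2\alpha_3=\re\big((\kappa\zeta+c_1)W\big),\\
\ep^2\alpha_4=\zeta h,\qquad\ep^2\alpha_5=\zeta W_R-2\re W_x,\\
\Mg=4g^{-1/2}\Big[g\big(2\alpha_2-\tfrac23\alpha_1-\tfrac23\alpha_3\big)-g'\big(\alpha_4-\tfrac13\alpha_5\big)\Big].
\end{gather*}
The function $\Mg$ will be the energy gained in one swing, divided by $\ep$. Finally, put
\[
\mu=(\alpha_4+\alpha_5)(\zeta_0),\qquad m=-\Mg'(\zeta_0),\qquad l=4\alpha_5(\zeta_0),\qquad b=\frac{2\re W_x(\zeta_0)}{\zeta_0}.
\]

\begin{definition}
The triple $(a,\gamma,\zeta_0)$ is \emph{admissible} if
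\[
W_I(\zeta_0)>0,\qquad\frac a4<\frac{W_R(\zeta_0)}{W_I(\zeta_0)}<\frac a2,\qquad\Mg(\zeta_0)=0,\qquad\ep^{1/6}<\mu<2\ep^{1/6}.
\]
\end{definition}

We fix $a_0$ small, and let $a$ range over a compact interval $I\subset(0,a_0)$. Constants may depend on $I$. All asymptotic notation refers to $\zeta_0\to\infty$, that is $\ep\to0$, and $\tO(\cdot)$ means $O(\cdot)$ up to a power of $|\log\ep|$. For admissible triples, $\ep^2\asymp e^{-\zeta_0}$.

\begin{lemma}\label{param}
For each $a\in I$ there are admissible triples with $\zeta_0$ arbitrarily large. For large $\zeta_0$, every admissible triple satisfies
\begin{equation}\label{sizes}
\gamma-\gamma_a=O(\ep^2),\qquad m\asymp|\log\ep|,\qquad l\asymp|\log\ep|,\qquad b\asymp\ep^2/|\log\ep|,
\end{equation}
with $m,l,b>0$. Moreover, every pair close enough to $(a,\gamma)$ belongs to an admissible triple close to $(a,\gamma,\zeta_0)$.
\end{lemma}

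\begin{proof}
Let $q=W_R/W_I$. Since $W'=-\kappa W$, we have $W_R'=(a-q)W_I$ and $W_I'=-(1+aq)W_I$. The condition on $\mu$ gives $h=-W_R(\zeta_0)+O(\ep^2/\zeta_0)$. The function $\mathcal N=\ep^2W_I(\zeta_0)\sqrt g\,\Mg/(4\zeta)$ does not depend on $\zeta_0$. Near $\zeta_0$, in the $C^1$ norm,
\[
\mathcal N=\tfrac23W_IW_R'-W_I'\big(h-\tfrac13W_R\big)+O(\ep^4/\zeta_0).
\]
For $a/4\le q\le a/2$, it follows that at $\zeta_0$
\[
\mathcal N=\tfrac23W_I^2\big(a-3q-2aq^2+o(1)\big),\qquad\mathcal N'=W_I^2\big(3q-\tfrac73a+E_a+o(1)\big),
\]
where $|E_a|\le Ca^2$ with an absolute constant. Thus $\mathcal N'(\zeta_0)<0$ and $m\asymp\zeta_0$. Also $l\asymp\zeta_0$, because $q>a/4$. By \eqref{limC}, $a\re W_x(\zeta_0)/W_I(\zeta_0)$ is close to $\frac34$, which gives the claim on $b$.

The argument of $W$ decreases at the constant rate $a$. So there are intervals of $\zeta_0$, arbitrarily far out, on which $W_I>0$ and $q$ runs from $a/4$ to $a/2$. On such an interval, choose $\gamma$ as a function of $\zeta_0$ so that $\mu=\frac32\ep^{1/6}$. Then $\mathcal N(\zeta_0)$ changes sign, so it vanishes somewhere. The last claim holds because this zero of $\mathcal N$ is simple and the other conditions are open.
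\end{proof}

For each $I$, take the pairs $(\beta_a,1/\gamma)$ coming from admissible triples with $a$ in the interior of $I$ and $\zeta_0$ larger than a threshold depending on $I$. We let $\mathcal P$ be the union of these sets. It is open, it lies in the supercritical region, and its closure contains the arc of Theorem \ref{thm1}. From now on an admissible triple with $\zeta_0$ large is fixed. Near $\zeta_0$, the functions $g,\alpha_j,\Mg$ and their first two derivatives are $O(|\log\ep|)$.

\subsection{Decomposition of $u$}

We write
\begin{equation}\label{dec}
u=U+v,\qquad U=U_1+U_2,\qquad U_j=\eta_je^{i\theta_j}Q(z_j),\qquad z_j=\eta_j(x-x_j),
\end{equation}
and impose the six conditions
\begin{equation}\label{orth}
\big\langle v,e^{i\theta_j}\psi(z_j)\big\rangle=0,\qquad j=1,2,\quad\psi\in\{\psi_\theta,\psi_\eta,\psi_x\}.
\end{equation}
Suppose that the pulses are far apart and of comparable size, and that $v/\eta_j$ is small in $L^\infty$. After scaling, the Jacobian of \eqref{orth} with respect to the parameters is close to an invertible diagonal matrix. So \eqref{orth} determines $\eta_j,\theta_j,x_j$ locally, as $C^1$ functions of $t$. Put
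\[
\eta=\sqrt{\eta_1\eta_2},\quad n=\log\frac{\eta_2}{\eta_1},\quad\ph=\theta_2-\theta_1,\quad\zeta=\eta(x_2-x_1),\quad X=\frac{x_1+x_2}2 .
\]
The pendulum variables are
\[
\tau=\ep\int_0^t\eta^2,\qquad P=\frac{2\omega n}\ep,\qquad\xi=\zeta-\zeta_0,\qquad H=\frac{P^2}2-g(\zeta)(1-\cos\ph).
\]
With $R=b^{-1/2}=\tO(\ep^{-1})$, we measure the remainder by
\[
\|v\|_*=\sup_x\frac{|v(x)|}{\eta\,\rho(\eta(x-X))},\qquad\rho(z)=\min\big(1+\dist(z,\{\pm\zeta_0/2\}),\,R\big)^{1/2}.
\]

\section{Existence}\label{exist}

\subsection{Proof of the existence assuming technical results}

We use three small numbers:
\[
r=\ep^{1/3},\qquad\ph_0=\ep^{1/4},\qquad\vartheta=\ep^{7/5}.
\]

\begin{definition}[The trap]
The set $\Vg$ consists of the functions \eqref{dec}--\eqref{orth} such that
\[
|\xi|\le4r,\qquad|P|\le3,\qquad\|v\|_*\le\ep^{9/5}.
\]
\end{definition}

In $\Vg$ we have
\begin{equation}\label{vinf}
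\|v\|_{L^\infty}\le\ep^{9/5}R^{1/2}\eta=\tO(\ep^{13/10})\,\eta .
\end{equation}

\begin{definition}[Cycles]
The \emph{box} is the set where $\dist(\ph,2\pi\Z)<\ph_0$. For $\sigma=\pm1$, let $\Sigma_\sigma\subset\Vg$ be defined by
\[
\ph\equiv\sigma\ph_0\pmod{2\pi},\qquad\sigma P>0,\qquad|H|\le2\vartheta,\qquad r\le\xi\le2r .
\]
For a solution starting in $\Sigma_\sigma$, let $H_j$ and $\xi_j$ be the values at its $j$-th entry into the box. It performs a \emph{cycle} ending in $\Sigma_{\sigma'}$ if it stays in $\Vg$ and, for some $M\ge1$,
\[
H_1,\dots,H_M\le-\vartheta,\qquad|H_{M+1}|\le\vartheta,
\]
and the next exit from the box takes place in $\Sigma_{\sigma'}$. The part of the cycle before the last entry is the \emph{burst}, and the rest is the \emph{pause}. A \emph{swing} goes from an exit to the next entry.
\end{definition}

The construction rests on three propositions.

\begin{prop}[Modulation equations]\label{mod}
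As long as a solution of \eqref{eq} stays in $\Vg$,
\begin{equation}\label{ode}
\begin{aligned}
\ph_\tau&=P+\ep\alpha_1\sin\ph+O(\ep^{3/2}),\\
P_\tau&=g\sin\ph+\ep P(\alpha_2+\alpha_3\cos\ph)+O(\ep^{3/2}),\\
\xi_\tau&=\ep(\alpha_4+\alpha_5\cos\ph)+O(\ep^{3/2}),
\end{aligned}
\end{equation}
with coefficients evaluated at $\zeta$, and $\eta|X_\tau|\le\tO(\ep)(|\sin\ph|+\ep)$. For $\tau_1<\tau_2$,
\begin{gather}
\int_{\tau_1}^{\tau_2}(1-\cos\ph)\,d\tau\le C\big(\ep^{1/6}(\tau_2-\tau_1)+r/\ep\big),\label{avg}\\
\log\frac{\eta(\tau_2)}{\eta(\tau_1)}=\frac b\ep(\tau_2-\tau_1)\big(1+\tO(\ep^{1/6})\big)+O(r).\label{grow}
\end{gather}
\end{prop}

\begin{prop}[Control of the remainder]\label{rem}
There is $K$, independent of $\ep$, such that as long as the solution stays in $\Vg$,
\[
\|v(t)\|_*\le K\,Y(t),\qquad Y(t)=\ep^{1.95}+\big(\eta(0)/\eta(t)\big)^{1/2}\|v(0)\|_* .
\]
\end{prop}

All our initial data satisfy $\|v(0)\|_*\le\ep^{1.85}$. By Proposition \ref{rem} and \eqref{grow}, such a solution can leave $\Vg$ only through the bounds on $\xi$ and $P$.

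We give bounded sets of initial data the topology of locally uniform convergence. Gronwall's lemma in the norm $\sup e^{-|x|}|\cdot|$ shows that uniformly bounded solutions depend continuously on their data in this topology. In $\Vg$ we have $|u|\le C\eta$, and $\eta$ is bounded on bounded intervals of $\tau$. Hence, if a solution has $|\xi|<4r$ and $|P|<3$ on a compact interval of $\tau$, the same is true for nearby data, and the parameters depend continuously on the data.

\begin{prop}[Stretching]\label{stretch}
Consider a continuous family of such solutions, indexed by $d$ in a compact interval $J$. Assume that they stay in $\Vg$ up to a time, continuous in $d$, at which they lie in $\Sigma_\sigma$. Assume that at this time $\xi=r$ at one end of $J$ and $\xi=2r$ at the other.

Then, for each $\sigma'=\pm1$, there is a compact subinterval of $J$ on which the solutions perform one more cycle, ending in $\Sigma_{\sigma'}$, and the same assumptions hold at the end of that cycle.

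In any cycle, $|\xi|\le3r$ and $|P|\le\frac52$. Measured in $\tau$, the pause has length $\asymp\ep^{-5/6}$ and the burst has length $\tO(\ep^{-2/3})$. Each swing, and each stay in the box during the burst, has length $O(|\log\ep|)$. During the burst, $\ph$ stays between two consecutive multiples of $2\pi$, and each swing crosses from one side to the other.
\end{prop}

These statements give the solutions we want.

\begin{prop}\label{trapped}
For every sequence $(\sigma_k)_{k\ge0}$ there is a solution of \eqref{eq} with $v(0)=0$ which stays in $\Vg$ for all $\tau\ge0$ and performs successive cycles from $\Sigma_{\sigma_k}$ to $\Sigma_{\sigma_{k+1}}$.
\end{prop}

\begin{proof}
Take the data in $\Sigma_{\sigma_0}$ with $\eta=1$, $X=\theta_1=0$, $H=0$, $v=0$ and $\xi=d\in[r,2r]$. Repeated use of Proposition \ref{stretch} gives a decreasing sequence of compact intervals. Any $d$ in their intersection works.
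\end{proof}

\subsection{Proof of the technical results}

\subsubsection{The finite dimensional part}

\begin{proof}[Proof of Proposition \ref{mod}]
Put $E_j^\eta=\partial_t\eta_j/\eta_j^3$, $E_j^\theta=\partial_t\theta_j/\eta_j^2-\omega$ and $E^x_j=\partial_tx_j/\eta_j$. Let $|E|$ be the largest of their moduli. By \eqref{pulse},
\begin{equation}\label{eqv}
v_t=(i+\nu)v_{xx}+(i+\gamma)\big(f(U+v)-f(U)\big)+F,
\end{equation}
where
\begin{multline*}
F=(i+\gamma_a)\big(f(U)-f(U_1)-f(U_2)\big)+(\gamma-\gamma_a)f(U)\\
-\sum_j\eta_j^3e^{i\theta_j}\big(E_j^\eta\Lambda Q+iE_j^\theta Q-E_j^xQ'\big)(z_j).
\end{multline*}
In $\Vg$ we have $n=O(\ep)$ and $|U_1U_2|\le C\ep^2\eta^2$.

\emph{Step 1: projection.} Use the frame of the first pulse: divide all functions by $\eta_1e^{i\theta_1}$, and take $z=z_1$ and $\int\eta_1^2dt$ as variables. Differentiate \eqref{orth} for $j=1$. The term $\langle\Lg v,\psi\rangle$ vanishes, since $\Lg^*$ preserves the span of the three functions $\psi$. The other terms containing $v$ are bounded by
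\[
C\int\big(|\psi|+(1+|z|)|\psi'|\big)\big(|E|+\ep^2+|U_2|+|v|\big)|v|\le C\ep^{9/5}|E|+C\ep^{18/5}.
\]
In $F$, the coefficients $E_2^\bullet$ contribute $\tO(\ep^2)|E|$, and $(\gamma-\gamma_a)(f(U)-f(Q))$ contributes $\tO(\ep^4)$. Next,
\[
f(U)-f(Q)-f(U_2)=f'(Q)U_2+O(|Q||U_2|^2),
\]
and the last term contributes $\tO(\ep^4)$. In this frame $U_2=e^{n+i\ph}Q(e^nz-\zeta e^{n/2})$. Since $|Q(y)-A2^\kappa e^{\kappa y}|\le Ce^{2y}$ on $\R$, replacing $Q$ by this exponential in $U_2$ costs $O(\ep^4)$. What remains is \eqref{defC}.

The second pulse is treated by reflection. The six resulting equations first give $|E|=O(\ep^2)$. Then, with
\[
G_\bullet(n,\ph)=\re\big(C_\bullet(n)e^{i\ph}\exp(-\kappa\zeta e^{n/2})\big),\qquad h_\theta=(\gamma-\gamma_a)\langle f(Q),\psi_\theta\rangle,
\]
they give, up to errors $O(\ep^{18/5})$,
\begin{align*}
E_1^\eta&=h+G_\eta(n,\ph),&E_1^\theta&=h_\theta+G_\theta(n,\ph),&E_1^x&=G_x(n,\ph),\\
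E_2^\eta&=h+G_\eta(-n,-\ph),&E_2^\theta&=h_\theta+G_\theta(-n,-\ph),&E_2^x&=-G_x(-n,-\ph).
\end{align*}
We also record that
\begin{equation}\label{force}
|F|\le C\ep^2\eta^3\big(e^{-|z_1|/2}+e^{-|z_2|/2}\big).
\end{equation}

\emph{Step 2: expansion in $n$.} Let $D=\eta^{-2}\partial_t=\ep\partial_\tau$. Since $\eta_1^2=e^{-n}\eta^2$ and $\eta_2^2=e^n\eta^2$, we have $Dn=e^nE_2^\eta-e^{-n}E_1^\eta$, and similarly for the other variables. Taylor's formula gives
\begin{align*}
Dn&=2W_I\sin\ph+n\big[2h+\re((\kappa\zeta+c_1)W)\cos\ph\big]+O(\ep^{18/5}),\\
D\ph&=2\omega n+2\im W_\theta\sin\ph+\tO(\ep^3),\\
D\log\eta&=h+W_R\cos\ph+\tO(\ep^3),\\
\eta D(x_2-x_1)&=-2\re W_x\cos\ph+\tO(\ep^3),\\
\eta DX&=-\im W_x\sin\ph+\tO(\ep^3).
\end{align*}
As $D\zeta=\zeta D\log\eta+\eta D(x_2-x_1)$, this proves \eqref{ode} and the bound on $X_\tau$.

\emph{Step 3: growth of $\eta$.} In $\Vg$ we have $\alpha_4+\alpha_5=\mu+\tO(r)$, and $r\ll\mu$. Hence
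\begin{equation}\label{xi}
\xi_\tau=\ep\mu(1+o(1))-\ep\alpha_5(1-\cos\ph).
\end{equation}
Since $\alpha_5\asymp|\log\ep|$ and $|\xi|\le4r$, integration gives \eqref{avg}. The identity $\zeta(h+W_R)=2\re W_x+\ep^2(\alpha_4+\alpha_5)$ shows that
\[
D\log\eta=b+\tO(\ep^{13/6})+O(\ep^2)(1-\cos\ph).
\]
Together with \eqref{avg} and \eqref{sizes}, this gives \eqref{grow}.
\end{proof}

\subsubsection{The infinite dimensional part}

\begin{proof}[Proof of Proposition \ref{rem}]
Since $dt=d\tau/(\ep\eta^2)$, estimate \eqref{grow} implies
\begin{equation}\label{etat}
\eta(t_1)^{-2}\asymp\eta(t_2)^{-2}+b(t_2-t_1)\qquad\text{for }t_1\le t_2 .
\end{equation}

Suppose the proposition fails. Then there are admissible triples with $\ep_k\to0$ and $a_k\to a\in I$, solutions in $\Vg$, numbers $K_k\to\infty$ and points $(\bar x_k,t_k)$ such that
\[
\|v(t)\|_*\le K_kY(t)\ \text{ on }[0,t_k],\qquad|v(\bar x_k,t_k)|\ge\tfrac12K_kY(t_k)\,\eta(t_k)\,\ell_k^{1/2}.
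\]
Here $\ell_k\in[1,R]$ is the value of $\rho^2$ at that point. By scaling, assume $\eta(t_k)=1$. For $t\le0$, put
\[
V_k(x,t)=\frac{v(\bar x_k+\ell_kx,\ t_k+\ell_k^2t)}{K_kY(t_k)\ell_k^{1/2}},
\]
and set $V_k=0$ before the initial time. Then $|V_k(0,0)|\ge\frac12$.

For earlier times, $\eta\le C$ and $\eta Y\le C\eta^{1/2}Y(t_k)$. Let $\mathcal Z_k(t)$ be the image of the two points $X\pm\zeta_0/(2\eta)$ in the new variables. Using \eqref{etat} and $bR^2=1$, we obtain
\begin{equation}\label{Vb}
|V_k(x,t)|\le C\Big(1+\frac{\ell_k^2}{R^2}|t|\Big)^{-1/4}\min\Big(\frac1{\ell_k}+\dist(x,\mathcal Z_k(t)),\ \frac R{\ell_k}\Big)^{1/2}.
\end{equation}
The points of $\mathcal Z_k$ move with speed $\tO(\ep^2)\ell_k=\tO(\ep)$, so they are at rest in the limit. On bounded time intervals $\eta\asymp1$. The initial values of $V_k$ are $O(1/K_k)$ on compact sets, because $\|v(0)\|_*\le Y(0)$.

Below, $V_k$ solves a heat equation with diffusion $i+\nu$ and locally bounded right-hand side. Duhamel's formula for cut-offs of $V_k$ then gives a locally uniform limit $V$ along a subsequence. This holds across the initial time as well, since the initial values tend to zero. In particular $V(0,0)\neq0$.

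\emph{Case 1: $\ell_k$ is bounded.} Then $\bar x_k$ stays at a bounded distance from one pulse, and the other pulse goes to infinity. By \eqref{force}, the source term of $V_k$ is $O(\ep^2/(K_k\ep^{1.95}))$, which tends to zero. By \eqref{vinf}, the terms of higher order in $v$ disappear as well. Since $|E|=O(\ep^2)$, the nearby pulse converges to $e^{i(\theta_0+\omega t)}Q(x-x_0)$ in the unscaled variables. After undoing the scaling and the rotation, $V$ solves $V_t=\Lg V$ for $t\le0$. It is $O((1+|z|)^{1/2})$ by \eqref{Vb}, and it inherits the orthogonality conditions. Proposition \ref{spec} gives $V=0$, a contradiction.

\emph{Case 2: $\ell_k\to\infty$.} The sets $\mathcal Z_k$ converge to a set $\mathcal Z$ of at most two points, and $0\notin\mathcal Z$. On compact sets away from $\mathcal Z$, the potential in the equation for $V_k$ is bounded by
\[
C\ell_k^2\big(|U|^2+|v|^2\big)\le C\ell_k^2e^{-c\ell_k}+R^2\,\tO(\ep^{13/5})\to0 .
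\]
The source also tends to zero there, by \eqref{force}. Thus $V_t=(i+\nu)V_{xx}$ on $(\R\setminus\mathcal Z)\times(-\infty,0]$.

If $\mathcal Z$ is empty, then $\ell_k=R$ for large $k$, and \eqref{Vb} gives $|V|\le C(1+|t|)^{-1/4}$. The heat semigroup is bounded on $L^\infty$, so $V=0$.

Otherwise $|V|\le C\dist(x,\mathcal Z)^{1/2}$. Extend $V$ from the component of $\R\setminus\mathcal Z$ containing $0$ by odd reflections. The result solves the equation across the reflection points: cutting off an odd test function at distance $\varrho$ from such a point costs $O(\varrho^{1/2})$. We obtain a solution on $\R\times(-\infty,0]$ which is $O((1+|x|)^{1/2})$. Representing it from time $t-L$ and differentiating the heat kernel gives $|V_x(x,t)|\le C_xL^{-1/4}$ for all $L\ge1$. So $V_x=0$, and $V=0$ because it vanishes on $\mathcal Z$. This is again a contradiction.
\end{proof}

\subsubsection{The topological argument}

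\begin{proof}[Proof of Proposition \ref{stretch}]
We work under the bounds $|\xi|\le4r$ and $|H|\le\ep^{3/5}$, which imply $|P|\le\frac52$. The estimates below show that they are never reached. From \eqref{ode} and $P^2=2H+2g(1-\cos\ph)$,
\begin{equation}\label{H}
H_\tau=\ep(1-\cos\ph)\Big[2g(\alpha_2+\alpha_3\cos\ph)-g\alpha_1(1+\cos\ph)-g'(\alpha_4+\alpha_5\cos\ph)\Big]+\tO(\ep^{3/2}).
\end{equation}

\emph{Step 1: a swing.} Outside the box $\sin^2(\ph/2)\ge\ep^{1/2}/5$, and
\[
|\ph_\tau|=2\sqrt g\,|\sin(\ph/2)|\Big(1+\frac{\tO(\ep^{3/5})}{\sin^2(\ph/2)}\Big).
\]
So the boundary of the box is crossed transversally, and entry and exit times are continuous in $d$. A swing is monotone in $\ph$ and lasts $O(|\log\ep|)$. During it, $H$ and $\xi$ vary by $\tO(\ep)$. Taking $\ph$ as the variable of integration, we find
\[
\int(1-\cos\ph)\,d\tau=\frac4{\sqrt g}+\tO(\ep^{1/2}),\qquad\int(1-\cos\ph)\cos\ph\,d\tau=-\frac4{3\sqrt g}+\tO(\ep^{1/2}).
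\]
Now use \eqref{H}, \eqref{xi} and $\Mg(\zeta)=-m\xi+\tO(r^2)$. Over one swing,
\begin{equation}\label{swing}
\Delta H=-\ep m\xi+\tO(\ep^{3/2}),\qquad\Delta\xi=-\ep l(1+o(1)).
\end{equation}

\emph{Step 2: the box.} Here $H_\tau=\tO(\ep^{3/2})$ and $\xi_\tau=\ep\mu(1+o(1))$. Take $|\ph|<\ph_0$. While $|H|\ge\vartheta/2$, we have $P^2+\ph^2\ge c\vartheta$, and \eqref{ode} gives
\[
(P\ph)_\tau\ge\tfrac12(P^2+\ph^2)\ge c\,(|P\ph|+\vartheta).
\]
Hence, if $|H|\ge\vartheta$ at some moment, the solution leaves the box within a time $O(|\log\ep|)$. Meanwhile $H$ changes by $\tO(\ep^{3/2})=o(\vartheta)$, and $\xi$ changes by $o(\ep)$. This has three consequences.
\begin{itemize}
\item A solution entering with $H\le-\vartheta$ cannot reach $\ph=0$. It leaves by the side through which it came.
\item For a solution entering with $H\ge\vartheta$, the sign of $\ph_\tau$ is that of $P$ and does not change. It leaves by the opposite side.
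\item A solution entering with $|H|\le\vartheta$ satisfies $|H|\le2\vartheta$ until it leaves, however long it stays.
\end{itemize}

\emph{Step 3: a burst.} Start in $\Sigma_\sigma$ with values $\xi_0\in[r,2r]$ and $|H_0|\le2\vartheta$. As long as all earlier entries had $H\le-\vartheta$, Steps 1 and 2 show that the increments of $(H_j,\xi_j)$ obey \eqref{swing}. There are at most $Cr/(\ep l)$ of them, and $\ep^{1/2}\ll r$. Summing,
\begin{equation}\label{parab}
\xi_j=\xi_0-j\ep l(1+o(1)),\qquad H_j=-\frac m{2l}\big(\xi_0^2-\xi_j^2\big)+o(r^2),
\end{equation}
where $m/l\asymp1$.

Note that $\ep r\gg\vartheta$. While $\xi_j\ge r/2$, each step lowers $H$ by at least $c\ep r$. While $|\xi_j|\le3r/4$, we have $H_j\le-cr^2$. Therefore
\begin{equation}\label{late}
j\ge1\ \text{ and }\ H_j\ge-\vartheta\quad\Longrightarrow\quad\xi_j<-3r/4 .
\end{equation}
In the region $\xi_j\le-r/2$, each step raises $H$ by at least $c\ep r$. Let $M(d)$ be the first $j\ge1$ with $H_j>-\vartheta$. By \eqref{parab},
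\[
\xi_{M(d)}=-\xi_0+o(r),\qquad M(d)=\frac{2\xi_0+o(r)}{\ep l}.
\]

\emph{Step 4: return to the separatrix.} Let $M=\min_JM(d)$, and let $d_0$ be the end of $J$ where $\xi_0=2r$. Comparing with the other end gives $M(d_0)>M+1$. The function $H_M$ is defined and continuous on $J$, and it exceeds $-\vartheta$ somewhere.

Let $J_1$ be the largest interval containing $d_0$ on which $H_M\le-\vartheta$. At its other end $d_1$ we have $H_M=-\vartheta$. The function $H_{M+1}$ is defined and continuous on $J_1$. By \eqref{late} and \eqref{swing}, $H_{M+1}(d_1)>\vartheta$, whereas $H_{M+1}(d_0)\le-\vartheta$. So there is an interval $J_2\subset J_1$ on which $|H_{M+1}|\le\vartheta$, with the values $-\vartheta$ and $\vartheta$ at its ends. On $J_2$ all solutions enter by the same side, and $-3r<\xi_{M+1}<-3r/4$.

\emph{Step 5: a pause.} For $d\in J_2$, follow the solution until it leaves the box or $\xi$ reaches $3r$. For each side, the set of $d$ which leave by that side with $\xi<3r$ is relatively open. These two sets are disjoint. By Step 2, each contains one end of $J_2$, and there the exit takes place with $\xi<0$.

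Take the set corresponding to $\ph\equiv\sigma'\ph_0$, and its component containing an end of $J_2$. The other endpoint of this component belongs to neither set, so that solution stays in the box as long as $\xi<3r$. By continuity, the value of $\xi$ at the exit tends to $3r$ as $d$ approaches this endpoint. Hence there is a subinterval on which this value stays in $[r,2r]$ and equals $r$ and $2r$ at the ends. By Step 2, $|H|\le2\vartheta$ at the exit. This is the required subinterval.

Finally, in any cycle $\xi$ increases during the pause by an amount $\asymp r$, at speed $\asymp\ep\mu$. The other statements about cycles follow from Steps 1--3.
\end{proof}

\section{Single point blow-up, chaos and discrete self-similarity}\label{final}

\subsection{Proof of Theorem \ref{thm1}}

Let $u$ be given by Proposition \ref{trapped}. Until the last step we use only that it stays in $\Vg$ and performs the cycles.

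\medskip\noindent\emph{Rate and shape.} Integrating $dt=d\tau/(\ep\eta^2)$ with \eqref{grow}, we see that $\tau=\infty$ corresponds to a finite time $T$, and
\begin{equation}\label{rate}
2b\,\eta^2(T-t)=1+\tO(\ep^{1/6}).
\end{equation}
Since $\|u(t)\|_{L^\infty}\asymp\eta$, the solution blows up at time $T$ at the Type I rate.

By \eqref{avg} and the Cauchy-Schwarz inequality, the mean of $|\sin\ph|$ over any interval of $\tau$ of length $\ep/b$ is $\tO(\ep^{1/12})$. Sum the bound on $X_\tau$ over such intervals, using \eqref{grow}. This shows that $X$ has a limit $x_*$, and that $\eta|X-x_*|=\tO(\ep^{1/12})$. Thus
\[
\eta(x_1-x_*)=-\tfrac12\zeta_0+\tO(\ep^{1/12}),\qquad\eta(x_2-x_*)=\tfrac12\zeta_0+\tO(\ep^{1/12}).
\]
Return to \eqref{GL} and \eqref{sim}. With \eqref{vinf} and \eqref{rate}, we obtain \eqref{shape}, with error $\tO(\ep^{1/12})B$, for
\[
\lambda_0=(2b\beta)^{-1/2},\qquad y_0=\zeta_0/(2\lambda_0),\qquad B=A\lambda_0\sqrt{\beta/\delta}.
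\]
This proves (i). By \eqref{rate}, $ds/d\tau=(2b/\ep)(1+o(1))$, so (ii) follows from Proposition \ref{stretch}.

\medskip\noindent\emph{Only one blow-up point.} The bounds above show that $x_*$ is a blow-up point. For the converse we adapt an argument of Giga and Kohn \cite{GK89}, using \eqref{eq}. Let $x_0\neq x_*$. By \eqref{vinf} and \eqref{rate}, near $(x_0,T)$ we have
\[
|u|\le\varrho\,(T-t)^{-1/2},\qquad\varrho=\tO(\ep^{3/10}).
\]
For a cut-off $\chi(x)$ supported near $x_0$,
\[
(\chi u)_t=(i+\nu)(\chi u)_{xx}+(i+\gamma)|u|^2\chi u+(i+\nu)\big(\chi''u-2(\chi'u)_x\big).
\]
Duhamel's formula gives, for $t_0$ close to $T$,
\[
\|\chi u(t)\|_{L^\infty}\le C_\chi\big(1+|\log(T-t)|\big)+C\varrho^2\int_{t_0}^t\frac{\|\chi u(t')\|_{L^\infty}}{T-t'}\,dt',
\]
with $C$ independent of $\ep$. By Gronwall's lemma, $|\chi u|\le C_\chi'(T-t)^{-1/4}$. Repeat the argument with a smaller cut-off. Now $|u|^2$ is integrable in time and the logarithm is absent, so $u$ is bounded near $(x_0,T)$.

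\medskip\noindent\emph{The limit set.} Consider the continuous, phase invariant functional
\[
\Phi(w)=B^{-2}\,w(y_0)\,\overline{w(-y_0)} .
\]
By \eqref{shape}, $|\Phi(w(s))-e^{i\ph(s)}|\le\frac1{20}$. In every interval of length $2C_0$, the function $\Phi(w(s))$ therefore comes within $\frac1{10}$ of both $1$ and $-1$. The same holds along every trajectory in $\Omega$. Along a self-similar solution $\Phi$ is constant. This proves (iii).

For (iv), we first show that $\Phi$ determines the signs. Call \emph{crossing} a time at which $\ph\equiv\pi\pmod{2\pi}$. By Proposition \ref{stretch}, there is $G$ such that, in the time $s$, swings last at most $G$, successive crossings of a burst are at most $G$ apart, and pauses last more than $10G$.

Let $w$ and $\tilde w$ be time translates of solutions performing cycles, with relative phases $\ph$ and $\tilde\ph$. Suppose that $|\Phi(w)-\Phi(\tilde w)|\le\frac14$ on some interval. Then $|e^{i\ph}-e^{i\tilde\ph}|\le\frac12$ there. At a crossing of one solution the other is in a swing, so it has a crossing within time $G$. Hence, away from the ends of the interval, the bursts of the two solutions correspond one to one, in order.

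For two corresponding bursts, take the first time at which one of the phases is at distance $\pi/2$ from $2\pi\Z$. Both solutions are then in the first swing of the burst, and $\sin\ph$ and $\sin\tilde\ph$ have the same sign. So corresponding bursts carry the same sign $\sigma$.

Now let $(\sigma_k)$ contain every finite word; each word then occurs infinitely often. For each word of length $L$, translate $w$ to the beginnings of its occurrences and extract a limit. We obtain $2^L$ trajectories in $\Omega$. By what precedes, the values of $\Phi$ on any two of them differ by at least $\frac14$ somewhere in $[-C_0,(L+2)C_0]$. Since $\Phi$ is uniformly continuous on $\Omega$, the topological entropy is at least $C_0^{-1}\log2$. \qed

\subsection{Proof of Theorem \ref{thm2}}

\emph{The return map.} Let $\mathcal C$ be the set of pairs $(H,\hat v)$ such that
\[
|H|\le2\vartheta,\qquad|\hat v|\le\ep^{1.9}\rho\ \text{ on }\R,\qquad\hat v\text{ is $C_1$-Lipschitz},
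\]
where $C_1$ is fixed below. It is convex, metrizable and compact for locally uniform convergence. Put $\mathcal B=\mathcal C\times[r,2r]$.

To $(H,\hat v,\xi)\in\mathcal B$ we associate the datum in $\Sigma_{\sigma_0}$ with $\eta=1$, $X=\theta_1=0$ and these values of $H$ and $\xi$. Its remainder $v$ is obtained by subtracting from $\hat v$ the combination of the six functions $e^{i\theta_j}(iQ,\Lambda Q,Q')(z_j)$ which restores \eqref{orth}. Then $\|v\|_*\le C\ep^{1.9}$, and $v=\hat v$ if $\hat v$ already satisfies \eqref{orth}.

Let $L$ be a large multiple of the period of $(\sigma_k)$. Let $\mathcal K\subset\mathcal B$ be the set of data which perform $L$ cycles, ending in $\Sigma_{\sigma_1},\dots,\Sigma_{\sigma_L}=\Sigma_{\sigma_0}$. At the final time, use scaling, translation and phase to restore $\eta=1$ and $X=\theta_1=0$. Denote the new values of $(H,v)$ and $\xi$ by $\Psi_1$ and $\Psi_2$.

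By \eqref{grow} and Proposition \ref{rem}, the new remainder has norm at most $\ep^{1.9}$ if $L$ is large. Since $|u|\le C\eta$, parabolic smoothing bounds its derivative by a constant independent of $C_1$; we take this constant as $C_1$. So $\Psi=(\Psi_1,\Psi_2)$ maps $\mathcal K$ into $\mathcal B$.

For given numbers $M$ of swings, the conditions defining the cycles are closed, and all entries and exits are transversal. Only finitely many values of $M$ occur. A solution determines its value of $M$, because an entry with $H\le-\vartheta$ and $\xi<-3r/4$ is followed by an exit with $\xi<0$. Hence $\mathcal K$ is compact and $\Psi$ is continuous.

\medskip\noindent\emph{A fixed point.} We argue in the spirit of \cite{PZ04}. By Proposition \ref{stretch}, every path in $\mathcal B$ from $\{\xi=r\}$ to $\{\xi=2r\}$ has a subpath in $\mathcal K$ on which $\Psi_2$ takes both values $r$ and $2r$. So every such path meets the compact set
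\[
\mathcal S=\{(c,\xi)\in\mathcal K:\Psi_2(c,\xi)=\xi\}.
\]
Let $\mathcal O$ be the set of points joined to $\{\xi=r\}$ by a path in $\mathcal B\setminus\mathcal S$. It is open and closed in $\mathcal B\setminus\mathcal S$, and it does not meet $\{\xi=2r\}$. Define $\chi=-\dist(\cdot,\mathcal S)$ on $\mathcal O$ and $\chi=\dist(\cdot,\mathcal S)$ elsewhere. Then $\chi$ is continuous, $\chi\le0$ on $\{\xi=r\}$, and $\chi\ge0$ on $\{\xi=2r\}$.

Extend $\Psi_1$ to a continuous map from $\mathcal B$ to $\mathcal C$ by Dugundji's theorem. By the Schauder-Tychonoff theorem, the map
\[
(c,\xi)\mapsto\Big(\Psi_1(c,\xi),\ \min\big(2r,\max(r,\xi-\chi(c,\xi))\big)\Big)
\]
has a fixed point. The signs of $\chi$ on the two faces force $\chi=0$ at this point. So it lies in $\mathcal S$ and is a fixed point of $\Psi$.

\medskip\noindent\emph{Conclusion.} The corresponding solution of \eqref{eq} satisfies
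\[
u(x,t_1)=\lambda e^{i\Theta}u\big(\lambda(x-X_1),0\big)
\]
for some $t_1>0$, $\lambda>1$ and $\Theta,X_1\in\R$. By uniqueness it repeats the same $L$ cycles forever, at smaller and smaller scales. It blows up at $T=t_1/(1-\lambda^{-2})$, and $x_*$ is the fixed point of $x\mapsto\lambda(x-X_1)$. Thus $w$ is periodic up to a phase, with period $2\log\lambda$, and it extends to all $s\in\R$.

The proof of Theorem \ref{thm1} applies to this solution. It gives \eqref{shape} and (ii), and shows that $w$ is not self-similar and determines $(\sigma_k)$ up to a shift. It also shows that $u$ is bounded on $\{1\le|x-x_*|\le\lambda\}\times(-\infty,T)$. By scaling, $|u|\le C/|x-x_*|$, that is $|w|\le C/|y|$. \qed

\appendix
\section{Spectral properties of $\Lg$}

We prove Proposition \ref{spec}.

\subsection{Eigenvalues near zero}

The operators $\Lg$, with domain $H^2$, depend analytically on $a$ near $a=0$. At $a=0$ we have the linearized cubic Schr\"odinger operator. For it, $0$ is an isolated eigenvalue whose generalized kernel is spanned by $iQ_0$, $\Lambda Q_0$, $Q_0'$, $izQ_0$ (Weinstein \cite{W85}). The dual basis is
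\[
\tfrac i2\Lambda Q_0,\qquad\tfrac12Q_0,\qquad-\tfrac12zQ_0,\qquad-\tfrac i2Q_0' .
\]
For small $a$, the spectrum in a fixed small disc therefore has multiplicity two in each parity, and the spectral projections are analytic in $a$.

The even part is spanned by $iQ$ and $\Lambda Q$. Hence $\psi_\eta\to Q_0/2$.

In the odd part, take the basis $e_1=Q'$ and $e_2$, the projection of $izQ_0$. Let $e_1^*,e_2^*$ be the dual basis. Then $\Lg e_1=0$ and $\Lg e_2=c_ae_1-\Gamma_ae_2$, with $c_a\to-2$. The number $-\Gamma_a$ is the trace of $\Lg$ on this space. At $a=0$,
\[
(\partial_a\Lg)v=2v''+\tfrac12Q_0^2(2v+\bar v)-2Q_0^2(\log\sech z)\,\bar v .
\]
The terms containing $\bar v$ cancel in the trace. Using $Q_0'''=Q_0'-3Q_0^2Q_0'$, we find
\[
\partial_a\Gamma_a\big|_{a=0}=\int\big(2Q_0'''+Q_0^2Q_0'\big)zQ_0=-4+\tfrac{20}3=\tfrac83 .
\]
So for small $a>0$ the spectrum near zero consists of $0$, with multiplicity three, and $-\Gamma_a<0$. Moreover $\psi_x=e_1^*+(c_a/\Gamma_a)e_2^*$, so $\Gamma_a\psi_x\to iQ_0'$.

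Finally, $\Lg^*\psi_\eta=\Lg^*\psi_x=0$ and $\Lg^*\psi_\theta=2\omega\psi_\eta$. The equation $\Lg^*\psi=0$ has the form $\psi''=\bar\kappa^2\psi+O(e^{-2|z|}|\psi|)$, and $\re\kappa=1$. Variation of constants gives the stated decay. This proves (i).

\subsection{Absence of other eigenvalues and of resonances}

Complexify by replacing $(v,\bar v)$ with independent functions $v=(v_1,v_2)$. The equation $\Lg v=\lambda v$ becomes
\begin{equation}\label{sys}
-v_j''+k_j^2v_j=G_j(v),\qquad k_1^2=\frac{\lambda+i\omega}{\nu+i},\qquad k_2^2=\frac{\lambda-i\omega}{\nu-i},
\end{equation}
where, with $c=(i+\gamma_a)/(i+\nu)$,
\[
G_1(v)=c\big(2|Q|^2v_1+Q^2v_2\big),\qquad G_2(v)=\bar c\big(2|Q|^2v_2+\bar Q^2v_1\big).
\]
We take $\re k_j\ge0$. For $a>0$ and $\re\lambda\ge0$, either $k_1=0$ or
\begin{equation}\label{sector}
-\tfrac\pi2+\tfrac12\arctan\nu\le\arg k_1\le\tfrac12\arctan\nu .
\end{equation}
The same holds for $\bar k_2$.

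Call a solution of \eqref{sys} \emph{outgoing} if it is bounded and $v_j'\pm k_jv_j\to0$ as $z\to\pm\infty$. Then
\begin{equation}\label{out}
(v_j'+k_jv_j)(z)=\int_z^\infty e^{-k_j(y-z)}G_j\,dy,\qquad(k_jv_j-v_j')(z)=\int_{-\infty}^ze^{-k_j(z-y)}G_j\,dy .
\end{equation}
If both $\re k_j>0$, these formulas hold for all solutions of polynomial growth, and such solutions decay exponentially.

\begin{lemma}\label{noout}
For small $a>0$, there is no nonzero outgoing solution with $\re\lambda\ge0$ and $\lambda\neq0$.
\end{lemma}

\begin{proof}
Suppose there are such solutions along a sequence $a\to0$, with $\|v\|_{L^\infty}=1$. Adding the two formulas \eqref{out} gives $|k_j|\,\|v_j\|_{L^\infty}\le C$, so $\lambda$ is bounded. Also $|v_j'\pm k_jv_j|\le Ce^{-2|z|}$ for $\pm z\ge0$, so $|v|\ge c>0$ somewhere in a fixed compact set. A subsequence therefore converges locally uniformly to a nonzero outgoing solution for $a=0$, with $k_1^2=1-i\lambda$ and $k_2^2=1+i\lambda$.

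\emph{The limit problem.} For $a=0$ the system is symmetric, so the Wronskian $[v,F]=v\cdot F'-v'\cdot F$ of two solutions is constant. It is a nondegenerate form on the four-dimensional space of solutions. Direct substitution shows that $F_{\pm k_1}$ and $\tilde F_{\pm k_2}$ are solutions \cite{K90}, where
\[
F_k=e^{-kz}\big((k+\tanh z)^2,\ -\sech^2z\big)
\]
and $\tilde F_k$ is $F_k$ with its components exchanged. Evaluating at a suitable end of the line gives
\[
[F_k,F_{-k}]=[\tilde F_k,\tilde F_{-k}]=2k(k^2-1)^2,\qquad[F_{\pm k_1},\tilde F_{\pm k_2}]=0
\]
for all choices of signs. An outgoing $v$ has zero Wronskian with $F_{k_1}$ and $\tilde F_{k_2}$, as one sees at $+\infty$. It has zero Wronskian with $F_{-k_1}$ and $\tilde F_{-k_2}$, as one sees at $-\infty$.

If $\lambda\notin\{0,\pm i\}$, these four solutions form a basis, so $v=0$, which is impossible. The limit $\lambda=0$ is excluded by the previous subsection. The cases $\lambda=\pm i$ are exchanged by conjugation, so assume $\lambda=-i$. Then $k_1=0$, $k_2=\sqrt2$, and $F_0,\tilde F_{\pm\sqrt2}$ are independent. Their Wronskian-orthogonal space is the line spanned by $F_0$.

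\emph{The threshold.} We may thus normalize the sequence so that it is bounded and converges locally uniformly to $F_0=(\tanh^2,-\sech^2)$, while $k_1\to0$. Then $v_1(0)\to0$ and $G_1\to-(\tanh^2)''$. By \eqref{out},
\[
\int G_1=2k_1v_1(0)+\int\big(1-e^{-k_1|y|}\big)G_1=(2+o(1))\,k_1 .
\]
Multiply \eqref{sys} by $F_0$ and integrate. In the first component write $\tanh^2=1-\sech^2$, and integrate by parts only the decaying terms. If $G^0$ denotes $G$ at $a=0$, the equation satisfied by $F_0$ gives
\[
\int G_1+O(|k_1|^2)=(k_2^2-2)\int v_2\sech^2+\int F_0\cdot(G-G^0)(v).
\]
We have the expansions
\begin{gather*}
k_2^2=2-4ia+O(a^2+|k_1|^2),\qquad c=1+\tfrac32ia+O(a^2),\\
|Q|^2=Q_0^2\big(1+O(a^2)\big),\qquad Q^2=Q_0^2\big(1+2ia\log\sech z+O(a^2(1+z^2))\big).
\end{gather*}
The off-diagonal terms cancel at order $a$, and we are left with
\[
(2+o(1))\,k_1=4ia\int\sech^4+6ia\int\sech^2(1-2\sech^2)+o(a)=\tfrac43ia+o(a).
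\]
Thus $k_1\ne0$ and $\arg k_1\to\pi/2$. This contradicts \eqref{sector}.
\end{proof}

\subsection{The Liouville theorem}

Fix a small $a>0$. Let $\mathcal Y$ be the space of continuous functions with finite norm $\|v\|_{\mathcal Y}=\sup(1+|z|)^{-1/2}|v|$. The operator $\Lg$ is sectorial on $\mathcal Y$. Off the two rays $\mp i\omega-(\nu\pm i)[0,\infty)$, the operator $\lambda-\Lg$ is Fredholm of index zero, because the potential is relatively compact. By Lemma \ref{noout}, it is invertible for $\re\lambda\ge0$, $\lambda\notin\{0,\pm i\omega\}$. Generalized eigenfunctions for $\lambda=0$ decay exponentially. So if $\phi$ is orthogonal to $\psi_\theta,\psi_\eta,\psi_x$, then $(\lambda-\Lg)^{-1}\phi$ is regular at $\lambda=0$.

Consider the sector $|\arg(\lambda+i\omega)|\le\frac\pi2+\frac12\arctan\nu$, in which $\re k_1\ge c|k_1|$. We claim that for $\lambda\neq-i\omega$ in this sector and close to its vertex,
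\begin{equation}\label{res}
\sup_ze^{-|z|}|v(z)|\le C|k_1|^{-3/2}\|(\lambda-\Lg)v\|_{\mathcal Y}.
\end{equation}
If not, there is a sequence with $k_1\to0$, left-hand side equal to $1$, and $|k_1|^{-3/2}\|(\lambda-\Lg)v\|_{\mathcal Y}\to0$. Formulas \eqref{out}, with the source added, give
\[
|v_j'\pm k_jv_j|\le Ce^{-|z|}+o(1)(1+|z|)^{1/2}\qquad\text{for }\pm z\ge0 .
\]
Hence $|v|\le C+o(1)(1+|z|)^{3/2}$. A subsequence converges locally uniformly to a nonzero outgoing solution with $\lambda=-i\omega$. This contradicts Lemma \ref{noout} and proves \eqref{res}. In particular $\lambda-\Lg$ is invertible there. The same holds near $i\omega$.

For $\phi$ as above, we can therefore move the contour in
\[
e^{t\Lg}\phi=\frac1{2\pi i}\int e^{\lambda t}(\lambda-\Lg)^{-1}\phi\,d\lambda
\]
into the open left half-plane, except at $\pm i\omega$, which it reaches along the edges of the two sectors. By \eqref{res}, the singularities there are of order $|\lambda\mp i\omega|^{-3/4}$, hence integrable. We obtain
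\[
\sup_ze^{-|z|}\,|e^{t\Lg}\phi|\le Ct^{-1/4}\|\phi\|_{\mathcal Y}\qquad\text{for }t\ge1 .
\]
If $v$ is as in (ii), then $v(t_0)=e^{t\Lg}v(t_0-t)$ for all $t_0\le0$ and $t>0$. Letting $t\to\infty$ gives $v=0$. \qed

\end{document}
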